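# Directed Multicut Parameterized by Cutset Size: A Dichotomy for All Hereditary Demand Classes

Claude

*Autonomous unpublished manuscript*

## Abstract

In Directed Multicut the input is a digraph, a list of source–sink demands and an integer $k$. The task is to delete at most $k$ arcs so that no demand has a path. The problem is W[1]-hard in $k$ already for four demands. It is fixed-parameter tractable for Skew Multicut, for Directed Multiway Cut and for three demands.

We determine the complexity, with $k$ as the only parameter, for every hereditary class of demand graphs. The number of terminals is unrestricted. There are three kinds of obstruction: a configuration of constant size, and two infinite families that we call ladders and webs. A class containing the first, or arbitrarily large members of either family, gives a W[1]-hard problem. Every other class admits a randomized $f(k)n^{O(1)}$ time algorithm. In particular, the three known tractable cases are instances of one algorithm, while Skew Multicut becomes W[1]-hard when a single independent demand is added.

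## 1 Introduction

In undirected graphs, Multicut is fixed-parameter tractable (FPT) in the cutset size whatever the demands are [MR14, BDT18]. Chu et al. [CLL+26] recently obtained running time $k^{O(k)}n^{O(1)}$. In digraphs the answer depends on the pattern of the demands.

A *demand graph* $H$ is a bipartite graph on *sources* and *sinks*, together called *terminals*. Its edges are the *demands*. A class $\mathcal H$ of demand graphs is *hereditary* if it is closed under deleting terminals.

> **Directed Multicut($\mathcal H$)**
> **Input:** A digraph $G$, a demand graph $H\in\mathcal H$ with its terminals placed on vertices of $G$, and an integer $k$.
> **Parameter:** $k$.
> **Question:** Is there a set $X$ of at most $k$ arcs such that $G-X$ has no $s$–$t$ path for any demand $(s,t)$?

Several terminals may share a vertex. Standard reductions, which keep $H$, make this equivalent to deleting non-terminal vertices.

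The classification is stated in the *concept lattice* $L$ of $H$. For each set of sinks, take the sources that have no demand to any of them, and order the resulting sets by inclusion. Each terminal corresponds to an element of $L$, and a source $s$ and a sink $t$ satisfy $s\le t$ exactly when $(s,t)$ is not a demand. Every element is a join of sources and a meet of sinks. A *fork* is a pair of incomparable elements.

**Definition 1 (Obstructions).** All elements below belong to $L$ and need not be distinct.

- A *frame* has lower elements $s,a^-,a^+$ and upper elements $t,b^-,b^+$. Both $a^\pm$ and $b^\pm$ are forks, $s\not\le t$, $\;s,a^-\le b^-$, and $a^+\le t,b^+$. A **knot** is a pair of frames such that each lower element of either one is below each upper element of the other.
- A **ladder** of order $n$ consists of pairs $s_i\not\le t_i$ for $0\le i\le n$. They satisfy $s_j\le t_i$ for $1\le i<j$, and $s_0\le t_i$ and $s_i\le t_0$ for $i\ge1$.
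- A **web** of order $n$ consists of pairs $s_p\not\le c_p$ and $d_p\not\le t_p$ for $p\in[n]^2$, and forks $a^\pm,b^\pm$, such that:
  - $s_p\le c_q$ when $q$ precedes $p$ in row-major order;
  - $d_p\le t_q$ when $q$ precedes $p$ in column-major order;
  - $s_p\le t_p$ and $d_p\le c_q$ for all $p,q$;
  - all of $s_p,d_p,a^\pm$ are below both $b^\pm$, and both $a^\pm$ are below all $c_p,t_p$.

**Theorem 1 (Main).** *Let $\mathcal H$ be hereditary. Suppose that no member has a knot and that, for some $N$, no member has a ladder or a web of order $N$. Then Directed Multicut($\mathcal H$) has a randomized algorithm with one-sided error and running time $f(k,N)\,n^{O(1)}$, for a computable $f$. Otherwise Directed Multicut($\mathcal H$) is W[1]-hard.*

**Background and Complexity.** The general problem is W[1]-hard [MR14], even for four demands [PW18]. Skew Multicut has demands $(s_i,t_j)$ for $i\ge j$. Its tractability underlies the algorithm for Directed Feedback Vertex Set [CLL+08]. Directed Multiway Cut has demands $(s_i,t_j)$ for $i\ne j$, and was solved by shadow removal [CHM13]. Hatzel et al. [HJL+23] solved three demands by combining shadow removal, flow-augmentation [KKPW25] and twin-width.

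**Methods and Corollaries.** The closest earlier work is [HJL+23]. From it we take the reduction to a constraint satisfaction problem (CSP) and the plan of deleting an irrelevant point from a large grid. The windows of Section 5 play the role of their "soybeans".

Three ingredients are new here:

- a form of isolation with bounded weights, which replaces shadow removal;
- a way to push cuts below the top of the lattice;
- CSP variables that range over long chains of terminals.

The hardness proofs use the path gadgets of [PW18] and [HJL+23].

| Demands | Complexity | Remark |
|---|---|---|
| Skew; multiway; three demands | FPT | [CLL+08, CHM13, HJL+23] |
| No two sources may reach the same two sinks | FPT | New |
| Linearly ordered groups, with paths allowed only upward inside a group | FPT | New |
| Skew plus one independent demand | W[1]-hard | New |

To verify the table, note that every knot and every web contains a fork below a fork. The lattice $2^3$ of three demands has no such configuration. In the second row, a fork below a fork, or a ladder of order 3, would give two sources below two sinks. In the third row every fork has join $\top$, which also excludes ladders of order 2. That row includes Skew Multicut and Directed Multiway Cut. The last row consists of ladders.

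**Related Work.** Erbacher et al. [EJTT14] studied partially ordered terminals. Demand patterns have been classified for Directed Steiner Network [FM23] and studied for the approximability of Multicut [CM17]. A different line of work restricts $G$, for example to be acyclic [KPPW15] or Eulerian [GSS26].

### 1.1 Proof Outline

Iterative compression gives a small vertex set $W$ that meets every demand path. Isolation makes the minimum solution $X$ unique. Hence every push that does not enlarge $X$ must leave it unchanged, in the forward and the backward direction at once.

A solution labels the vertices by elements of $L$. Excluding ladders confines the label of each $w\in W$ to a few chains. Near the top or bottom of $L$, pushing determines the label up to a bounded number of choices. Elsewhere the label becomes a variable.

Flow-augmentation then turns the cuts into and out of each $w$ into a CSP. This CSP is tractable unless two cuts have a large grid of common arcs. We select one arc of such a grid. If it were the arc of $X$, the labels around it would exhibit an obstruction or permit a nontrivial push. So it can be discarded.

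**Paper Organization.** Section 2 collects tools and Section 3 gives the framework. Section 4 develops pushing, Section 5 solves the CSP, and Section 6 proves hardness.

## 2 Preliminary

### 2.1 Basics

Parallel arcs are allowed. An *undeletable* arc stands for more parallel copies than the budget. By attaching pendant vertices, we assume that terminals are distinct non-adjacent vertices, that no arc enters a source, and that no arc leaves a sink.

Until Section 6, $H$ has no knot and no ladder or web of order $N$. *Bounded* means bounded by a computable function of $k$ and $N$. Algorithms run in bounded times polynomial time. To *guess* an object is to branch over a bounded list that contains it whenever the earlier guesses were right. A branch that exceeds a stated bound is abandoned.

Given an arc set $X$, "reaches" refers to $G-X$ unless another graph is named. A vertex set is *closed* if no arc of $G-X$ leaves it. A *labeling* is a map $g:V(G)\to L$ that is nondecreasing along the arcs of $G-X$, with $g(s)\ge s$ on sources and $g(t)\le t$ on sinks. A labeling exists exactly when $X$ is a solution.

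Let $\ell(z)$ be the join of the sources that reach $z$, and $u(z)$ the meet of the sinks that $z$ reaches. For a solution, these are the least and the greatest labeling. Reversing all arcs and the order of $L$ preserves the obstructions, so every lemma has a *dual*.

An element is *high* if the elements above it form a chain, *low* if those below it form a chain, and *central* if it is neither.

**Lemma 1.** *(a) Every join of sources is the join of at most three of them. In particular, $L$ has polynomial size.*

*(b) Let $e\not\le t$. If some elements of the form $x\vee e$ with $x\le t$ form a chain, then fewer than $N$ of them are strictly above $e$.*

*Proof.* (a) An irredundant join of four sources gives pairs $s_i\not\le t_i$ with $s_i\le t_j$ for $i\ne j$. Then $(s_1,s_1,s_2;t_1,t_2,t_1)$ and $(s_3,s_3,s_4;t_3,t_4,t_3)$ form a knot.

(b) Suppose that $l_i=x_i\vee e$ satisfy $l_1>\dots>l_N>l_{N+1}=e$. The pairs $(x_i,l_{i+1})$, with zeroth pair $(e,t)$, form a ladder of order $N$. ∎

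### 2.2 Separators

Let $\delta(Y)$ be the set of arcs leaving $Y$. Let $\kappa(M,B)$ be the minimum of $|\delta(Y)|$ over sets $Y\supseteq M$ disjoint from $B$, or $\infty$ if there is none. The minimizers are called *sides*. They are closed under union and intersection, and the largest is denoted $\mathrm{cl}(M)$.

Adding a vertex outside $\mathrm{cl}(M)$ to $M$ increases $\kappa$. So does adding a vertex of the smallest side to $B$.

The next lemma is an algorithmic form of Marx's anti-isolation lemma (see [PW18]).

**Lemma 2 (Witnesses).** *Given vertex sets $A$ and $B$, one can compute a bounded set $B^*\subseteq B$ such that, for every $X$ with $|X|\le k$, if $A$ reaches $B$ then $A$ reaches $B^*$.*

*Proof.* Add a vertex $\tau$ with one arc from each vertex of $B$. Run the following procedure, starting with $A'=A$. Find a maximum family of arc-disjoint $A'$–$\tau$ paths. For up to $k+1$ of them, put the vertex before $\tau$ into $B^*$. If there are at most $k$ paths, recurse on $A'\cup\{z\}$ for every head $z\ne\tau$ of an arc leaving $\mathrm{cl}(A')$. Each call increases the flow, so the recursion tree is bounded.

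Suppose that $A$ reaches $B$ and every vertex of $A'$. If there are $k+1$ paths, one of them avoids $X$. Otherwise take an $A$–$B$ path in $G-X$, extend it to $\tau$, and consider an arc on which it leaves $\mathrm{cl}(A')$. Either this arc enters $\tau$, and its tail is in $B^*$, or $A$ reaches its head and we follow that recursive call. ∎

**Lemma 3 (Chains).** *For a vertex $z$, one can compute a bounded number of chains whose union contains $\ell(z)$ for every $X$ with $|X|\le k$.*

*Proof.* Call $x$ attainable if $x=\ell(z)$ for some such $X$. We can test this by enumerating, in the reversed graph, the at most $4^k$ important cuts between $z$ and the sources not below $x$ [CFK+15, Chapter 8]. By Dilworth's theorem it remains to bound antichains of attainable elements.

Let $x_1,x_2,\dots$ be a long such antichain. Write $x_i=s_i^1\vee s_i^2\vee s_i^3$, where these sources reach $z$ in $G-X_i$. By Ramsey's theorem we may assume that, for $i\ne j$, the truth of $s_i^a\le x_j$ depends only on $a$ and on whether $i<j$. Incomparability gives an index $a$ with $s_i^a\not\le x_j$ for all $i<j$, and an index $b$ with $s_i^b\not\le x_j$ for all $i>j$.

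If also $s_i^a\not\le x_j$ for $i>j$, then $s_i^a$ is the only one of $s_1^a,s_2^a,\dots$ that reaches $z$ in $G-X_i$. The dual of Lemma 2 then bounds the length. So $s_i^a\le x_j$ for $i\ge j$, and likewise $s_i^b\le x_j$ for $i\le j$. The pairs $(s_i^a,x_{i+1})$ for $i\ge2$, with zeroth pair $(s_2^b,x_1)$, form a long ladder, a contradiction. ∎

### 2.3 Flow-Augmentation and Permutation CSP

**Theorem 2 ([KKPW25, Theorem 1.1]).** *There is a randomized polynomial-time algorithm that, given a digraph, vertices $s,t$ and an integer $k$, adds undeletable arcs. For each minimal $s$–$t$ cut $Z$ of size at most $k$, with probability $2^{-O(k^4\log k)}$ the set $Z$ is a minimum $s$–$t$ cut afterwards.*

Consider CSPs with finite linearly ordered domains and two kinds of binary constraints. In a *monotone* constraint, an allowed pair stays allowed when its first value decreases or its second value increases. A *permutation* constraint is a partial bijection. An *$r$-grid* in it consists of allowed pairs $e_{ij}$, $i,j\in[r]$, such that a smaller $i$ implies a smaller first value and a smaller $j$ implies a smaller second value.

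**Theorem 3 ([HJL+23, Sections 2 and 3]).** *Given $r$ and such a CSP with at most $q$ variables and constraints, one can in time $f(q,r)n^{O(1)}$ either solve it or find an $r$-grid in a permutation constraint.*

That paper uses downward-closed constraints. Monotone ones reduce to these by giving each variable a copy with reversed order.

## 3 Framework

**Part I: Iterative compression.** Insert the arcs one at a time. The previous solution together with the new arc is a solution of size at most $k+1$. Choosing a non-terminal end of each of its arcs gives a set $W$ of at most $k+1$ vertices that meets every demand path. It therefore suffices to find a solution when $W$ is given.

**Part II: Isolation.** The usual isolation lemma [MVV87] uses weights that grow with the input. We need bounded weights, and obtain them by iterating Valiant–Vazirani sampling [VV86].

**Theorem 4.** *An instance with $m$ arcs can be turned into an equivalent one by replacing arcs with parallel copies and raising the budget to $k(k+1)^{k+1}$. If it is a yes-instance, its minimum solution is then unique with probability at least $(8\log_2m+16)^{-k}$.*

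*Proof.* For each $i\in[k]$, choose $j$ uniformly from $\{1,\dots,\lceil\log_2m\rceil+1\}$, and put each arc into $A_i$ independently with probability $2^{-j}$. Replace each arc $e$ by
$$(k+1)^{k+1}-\sum_{i:\,e\in A_i}(k+1)^{k-i}$$
copies. Over any $k+1$ arcs, the subtracted terms total less than $(k+1)^{k+1}$. So the new budget pays for exactly the sets of at most $k$ old arcs. The new minimum solutions are the old ones that lexicographically maximize $(|X\cap A_1|,\dots,|X\cap A_k|)$.

Consider the old minimum solutions that survive the first $i-1$ comparisons. Let $U$ be the set of arcs lying in some but not all of them. If $U\ne\emptyset$, one choice of $j$ has $2^{j-2}<|U|\le2^{j-1}$, and then $|A_i\cap U|=1$ with probability at least $1/8$. In that event the common part of the survivors grows. After $k$ successes only one survivor is left. ∎

From now on $k$ is the new budget and $X$ is the unique minimum solution.

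**Part III: Pinning the labels of $W$.** A *pinning* is the restriction $\lambda$ of a labeling to $W$.

**Theorem 5.** *One can guess chains $C_w\subseteq L$, $w\in W$, such that some pinning has $\lambda(w)\in C_w$ for all $w$, and each $C_w$ is a singleton or consists of central elements.*

**Part IV: Solving the pinned instance.**

**Theorem 6.** *Given such chains, one can find a solution of size at most $k$ with probability at least the inverse of a bounded number.*

*Proof of the algorithmic part of Theorem 1.* Apply Theorems 4, 5 and 6, and verify every output. Since $(\log m)^k\le f(k)\,m$, a bounded times polynomial number of repetitions makes the failure probability of each compression step at most $1/(3m)$. ∎

## 4 Pushing

Fix a pinning $\lambda$. The *origins* are the sources and the vertices of $W$. The *destinations* are the sinks and the vertices of $W$. In inequalities, $w\in W$ stands for $\lambda(w)$.

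A *request* is a pair $(a,y)$ of an origin and a destination with $a\not\le y$, at least one of which is in $W$. The set $X$ cuts all requests. Conversely, any set that cuts all requests is a solution, because every demand path meets $W$.

### 4.1 Regions and Scales

A *region* is a vertex set $K$ with a bounded set $\Pi\subseteq K$ of *ports*, such that $W\cap K\subseteq\Pi$ and every arc with tail in $K\setminus\Pi$ has its head in $K$. These arcs form a digraph $D$ on $K$.

**Lemma 4.** *Given sets $M$ and $B$ such that $M$ does not reach $B$, one can guess a set $K\supseteq M$ with $|\delta(K)|\le k$ that does not reach $B$.*

*Proof.* The vertices that do not reach $B$ form a closed set, so $\kappa(M,B)\le k$. Let $K$ be the smallest side. If $K$ reaches $B$, so does the tail of some arc of $\delta(K)$. Guess that tail, add it to $B$, and repeat. This increases $\kappa$ and does not change which vertices reach $B$. ∎

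Let $e$ be high. The *scale* of $e$ is the chain $e=c_0<\dots<c_h=\top$ consisting of $e$, $\top$, the *levels* $\lambda(w)\vee e$, and the predecessor, among the elements above $e$, of each level other than $e$. Its length is bounded. Let $B_0$ be the set of destinations $y\ge e$. For $j\ge1$, let $B_j$ be the set of destinations $y>c_{j-1}$. Then:

$$\text{every request }(a,y)\text{ with }y\in B_j\text{ has }a\not\le c_j.\tag{1}$$

This is immediate if $j=0$ or $c_j$ covers $c_{j-1}$. Otherwise no level lies in $(c_{j-1},c_j]$. If $y\in W$, this gives $y>c_j$. If $a\in W$ and $a\le c_j$, it gives $a\le c_{j-1}<y$, so $(a,y)$ is not a request.

**Lemma 5 (Pushing).** *Take a region, and delete some arcs of $X$ from $D$. Suppose that the tails of the remaining arcs of $X$ in $D$ are reached only by origins $a\le c_j$. Let $E$ be a closed set whose destinations all lie in $B_j$. Put $E_K=E\cap K$, and let $O$ consist of $\Pi\setminus E$ and the sinks of $K$ outside $B_j$. Then:*

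1. *No arc of $X$ in $D$ has both ends in $E$.*
2. *For every $M\subseteq E_K$ we have $\kappa_D(M,O)\le k$ and $\delta_D(E_K\cup\mathrm{cl}(M))=\delta_D(E_K)$, where $\mathrm{cl}$ is taken in $D$ with respect to $O$.*

*Proof.* Restoring an arc as in item 1 only connects origins below $c_j$ to destinations in $E$. By (1), the result is a smaller solution, which is impossible.

For item 2, the set $E_K$ misses $O$ and $\delta_D(E_K)\subseteq X$. This gives the bound on $\kappa_D$. Let $Y=E_K\cup\mathrm{cl}(M)$. Submodularity gives $|\delta_D(Y)|\le|\delta_D(E_K)|$. Define
$$X'=(X\setminus\delta_D(E_K))\cup\delta_D(Y).$$

No arc of $G-X'$ leaves $E\cup Y$. Indeed, restored arcs have their heads in $Y$, and no vertex of $Y\setminus E$ is a port. Also, all destinations of $E\cup Y$ lie in $B_j$.

A request path in $G-X'$ must use a restored arc. Its origin reaches the first such arc in $G-X$, and so is below $c_j$. Its destination lies in $E\cup Y$. This contradicts (1), so $X'$ is a solution.

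Uniqueness gives $X'=X$. Hence $\delta_D(E_K)\subseteq\delta_D(Y)$, and the two sets are equal by cardinality. ∎

**Lemma 6.** *Suppose we are given a region, a high element $e$, the levels of $W$, and an index $j$ such that every destination reached from $K$ is comparable with $c_j,\dots,c_h$. Then one can guess the set of arcs of $X$ in $D$ whose tail is reached by an origin $a\not\le c_j$.*

*Proof.* For index $h$ this set is empty. Suppose that the set for some $i>j$ has been found and deleted from $D$. Let $E_K$ be the set of vertices of $K$ reached by an origin not below $c_{i-1}$, and let $E$ be the set that $E_K$ reaches. A destination in $E$ is comparable with $c_{i-1}$ and not below it, so it lies in $B_i$. Thus Lemma 5 applies.

Guess $\Pi\setminus E$, which determines $O$, and start with $M=\emptyset$. While $E_K\not\subseteq\mathrm{cl}(M)$, apply Lemma 2 to $K\setminus\mathrm{cl}(M)$ to guess a vertex of $E_K\setminus\mathrm{cl}(M)$, and add it to $M$. Each step increases $\kappa_D(M,O)$, so there are at most $k$ steps.

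At the end $\delta_D(\mathrm{cl}(M))=\delta_D(E_K)$. By item 1 of Lemma 5, these are all the remaining arcs of $X$ in $D$ with tail in $E$. ∎

The argument that each marked vertex raises the flow also underlies the hitting set lemma of [KL23, CLL+26].

### 4.2 Proof of Theorem 5

**Lemma 7.** *For a high element $e$, one can guess $\ell(w)\vee e$ for all $w\in W$.*

*Proof.* Call $\ell(z)\vee e$ the level of a vertex $z$. It is $e$ or the largest level of a source that reaches $z$. We use induction on $k$. If we can guess an arc of $X$, we delete it and start again, which changes no level.

*A region.* Let $F=\{z:u(z)\ge e\}$, and guess $W\setminus F$. By Lemma 1(b), the sources that reach a given vertex outside $F$ have fewer than $N$ levels above $e$. Repeated use of the dual of Lemma 2 therefore guesses the levels of all sources that reach $W\setminus F$. Call these levels, and $e$, *special*. Let $A$ be the set of sources whose level is not special.

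Lemma 4 gives a set $K\supseteq A$ that does not reach $W\setminus F$. Let $\Pi$ consist of $W\cap K$ and the tails of $\delta(K)$. Let $K'$ consist of $W\cap K$ and all $z\in K\setminus W$ such that the sources reaching $z$ in $G-W$ have join at least $e$. Then $K'$ is a region with ports $\Pi\cap K'$.

Moreover $K'\subseteq F$. A path of $G-X$ from $K'$ to a sink either meets $W\cap F$ or lies in $G-W$, and $G-W$ contains no demand path. We use the pinning given by $\ell\vee e$ on $F$ and $\ell$ elsewhere. Every destination reached from $K'$ is then above $e$.

*The next level.* We determine the levels in decreasing order. Let $W'$ be the set of vertices of $W$ whose level is still unknown, and let $\theta$ be their largest level. If $\theta$ is special or has occurred before, we guess it directly. Otherwise a source in $A$ of level $\theta$ reaches $W'$ by a path that meets $W$ only at its end.

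We maintain a set of *marked* vertices that are known not to reach $W'$. A level is *live* if a source in $A$ of that level has a path in $G$ to $W'$ that avoids the marked vertices and meets $W$ only at its end. The level $\theta$ is live.

Take the $kN+1$ highest live levels, with one path for each. If $\theta$ is among them, guess it. Otherwise they all exceed $\theta$. Follow each path up to its first vertex in $\Pi\cup W$.

Suppose one of these segments avoids $X$. Its last vertex has level above $\theta$, so it does not reach $W'$. It is therefore an unmarked tail of $\delta(K)$. Guess it, mark it, and repeat. This happens at most $k$ times.

Otherwise $N$ of the segments have the same first arc of $X$. By Lemma 1(b), its tail is in $K'\setminus\Pi$. Let $e'$ be the predecessor of the lowest chosen level. That tail is reached by a source not below $e'$. All levels in $W'$ are at most $e'$, so the levels of $W$ relative to $e'$ are known. Lemma 6, applied to $K'$ with $e'$ and $j=0$, yields an arc of $X$. ∎

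*Proof of Theorem 5.* By Lemma 3, guess a chain containing $\ell(w)$ for each $w$. If $\ell(w)$ is low, let $e_w$ be the greatest low element of this chain, and guess $x_w=u(w)\wedge e_w$ by the dual of Lemma 7. Note that $\ell(w)\le x_w$. For all other $w$, put $x_w=\bot$.

The map $z\mapsto\ell(z)\vee\bigvee\{x_w:w\text{ reaches }z\}$ is bounded by $u$, so it is a labeling. Let $\lambda$ be its restriction to $W$. After guessing which vertices of $W$ reach which, we have $\lambda(w)=\ell(w)\vee y_w$ for a known element $y_w$.

If $\ell(w)$ is low, then $\lambda(w)=y_w$. Otherwise $\lambda(w)$ is not low, and it lies in a known chain of elements above $y_w$. If $\lambda(w)$ is high, let $e$ be the least high element of that chain. Then $\lambda(w)=\ell(w)\vee e$, which Lemma 7 guesses. In the remaining case, let $C_w$ be the set of central elements of the chain. ∎

### 4.3 Few Thresholds

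From now on $\lambda$ is the pinning of Theorem 5.

**Lemma 8.** *Let $z_1,\dots,z_m$ be distinct vertices. One can compute a set of positions, of bounded size independent of $m$, that contains every $r$ with the following property. Let $E$ be the set reached from $z_1,\dots,z_{r-1}$. There is a high element $c$ such that:*

1. *every destination in $E$ is above $c$;*
2. *every destination reached from some $z_i$, $i\ne r$, is comparable with all elements above $c$;*
3. *$G-E$ has a path from $z_r$ that ends in $W$, or at a sink $t$ such that $\lambda(w)\le c$ and $\lambda(w)\not\le t$ for some $w\in W$.*

*Proof.* We may raise $c$ to the least destination in $E$, or to $\top$ if there is none.

We first guess a high element $e\le c$. If $c=\lambda(w)$, then $C_w$ is a singleton and we take $e=c$. Otherwise $c$ is the meet of the sinks in $E$. Add a directed path $z'_0z'_1\dots z'_m$ and the arcs $z'_iz_i$. Deleting $X$ and the arc $z'_{r-1}z'_r$ makes $u(z'_0)=c$. The dual of Lemma 3 thus gives a chain containing $c$, from a list independent of $r$. Let $e$ be its least high element.

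If $C_w$ is central, then $e\not\le\max C_w$. By Lemma 1(b) there are at most $N$ choices for $\lambda(w)\vee e$. So we can guess the scale of $e$ and the least $j$ with $c\le c_j$. All destinations of $E$ lie in $B_j$.

Let $B$ be the set of destinations incomparable with some element above $c_j$. We guess $B\cap W$. If $z_r$ reaches $B$, it is the only $z_i$ that does, and the dual of Lemma 2 lists its position.

Otherwise Lemma 4 gives a set $K$ that contains all $z_i$ and does not reach $B$. Its ports are $W\cap K$ and the tails of $\delta(K)$. Guess the arcs described in Lemma 6 and make their tails ports as well. Lemma 5 now applies to $E$, and we guess $O$.

The path in item 3 stays in $D$ until its first port, and that port is in $O$. If the path has no port, it ends at $t$, and $t\in O$ by (1). It avoids $E$, so it uses no arc of $\delta_D(E_K)$. Lemma 5 gives $z_r\notin\mathrm{cl}(\{z_1,\dots,z_{r-1}\})$.

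Hence $\kappa_D(\{z_1,\dots,z_i\},O)$ is at most $k$ for $i=r-1$ and increases at $i=r$. In each branch at most $k+1$ positions have this property. Output all of them. ∎

## 5 Removing Grids

This section proves Theorem 6.

### 5.1 Two Cuts for Each Vertex of $W$

Guess which pairs satisfy $\lambda(w)\le\lambda(w')$. Let $C_w=\{x_1<\dots<x_n\}$.

The *in-network* of $w$ is $G$ together with a *dial*. The dial has vertices $\gamma_n,\dots,\gamma_0$ and deletable arcs $\gamma_i\gamma_{i-1}$, where the $i$-th arc represents $x_i$. We add the following undeletable arcs:

- the reverse of each dial arc, and the arc $\gamma_0w$;
- for each source $s\not\le x_1$, the arc $\gamma_is$, where $i$ is largest with $s\not\le x_i$;
- the arc $\gamma_nw'$ for each $w'\in W$ with $\lambda(w')\not\le\lambda(w)$.

The *start* of the network is $\gamma_n$ and its *end* is $w$. A small cut $\delta(Y)$ between them contains exactly one dial arc. If that arc represents $x_i$, the cut separates all sources $s\not\le x_i$ from $w$.

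The *out-network* of $w$ is the dual construction. Its cuts separate $w$ from all sinks $t\not\ge x_i$.

Let $\mathcal U=\{x:x\not\le\lambda(w)\}$ for the in-network and $\mathcal U=\{x:x\ge\lambda(w)\}$ for the out-network. Both sets are upward closed.

**Lemma 9.** *There is one labeling $g$ extending $\lambda$ such that the following holds for every network, with $R=\{z:g(z)\in\mathcal U\}$. There is a minimal start–end cut $Z$ consisting of the dial arc of $\lambda(w)$ and some arcs of $\delta_G(R)\subseteq X$. Each of the latter lies on a start–end path that avoids this dial arc, and whose vertices in $G$ are in $R$ before the arc and outside $R$ after it.*

*Proof.* Let $\ell'(z)$ be the join of the origins that reach $z$, and $u'(z)$ the meet of the destinations that $z$ reaches. Let $Q_w$ be the set of vertices that have a path in $G$ to $w$ on which $\ell'\le\lambda(w)$. No arc of $G-X$ enters $Q_w$. Therefore
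$$g(z)=u'(z)\wedge\bigwedge\{\lambda(w):z\in Q_w\}$$
is a labeling with $\ell'\le g\le u'$. In particular, it extends $\lambda$.

For the in-network, take the arcs entering $Q_w$. The tail of such an arc has $\ell'\not\le\lambda(w)$. It is thus reached from an origin $a\not\le\lambda(w)$, by a path in $R$. Its head has a path to $w$ inside $Q_w$, and $Q_w$ misses $R$.

For the out-network, take the arcs leaving the set of vertices reachable from $w$ in $G[R]$. The head of such an arc has $g\not\ge\lambda(w)$. So it reaches a destination $y\not\ge\lambda(w)$, or it lies in some $Q_{w'}$ with $\lambda(w')\not\ge\lambda(w)$. In both cases it has a path to such a destination outside $R$.

These paths, and the dial itself, show that the cuts are minimal. ∎

The conclusion of Lemma 9 is self-dual. It is the only property of $g$ used below.

### 5.2 The CSP

Apply Theorem 2 to each network with budget $k+1$, and assume that every $Z$ becomes a minimum cut. Fix a maximum family of arc-disjoint start–end paths in each augmented network. Each path leaves every side once and never re-enters it.

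Let $e$ be an arc in some minimum cut. Define $\mathrm{near}(e)$ as the smallest side containing its tail, and $\mathrm{far}(e)$ as the largest side omitting its head. Both sets grow as $e$ moves along a flow path.

Each flow path $P$ becomes a variable $e_P$. Its values are the arcs of $P$ that lie in some minimum cut, in path order. In each network, guess the path that carries the dial arc of $Z$ and restrict it to dial arcs. Restrict all other paths to arcs of $G$. The constraints are as follows.

1. For paths $P,P'$ of the same network, the head of $e_{P'}$ is not in $\mathrm{near}(e_P)$. These constraints are monotone. They hold exactly when the chosen arcs form a minimum cut, whose side is the union of the sets $\mathrm{near}(e_P)$.
2. The two dials of $w$ select the same element of $C_w$. This is a monotone bijection, so it has no 2-grid.
3. Guess the partition of the remaining paths into at most $k$ classes, according to the arc of $X$ at which they cross their cut $Z$. Paths in one class choose the same arc. These are permutation constraints.

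The cuts $Z$ satisfy the CSP. Conversely, any satisfying assignment selects at most $k$ arcs of $G$ and an element $x\in C_w$ for each $w$. After these arcs are deleted, every path from a source $s$ through $w$ to a sink $t$ has $s\le x\le t$. So they form a solution.

**Lemma 10.** *There is a bounded $r$ such that, given an $r$-grid in a constraint of the third kind, one can find an arc of the grid that is not the arc of $X$ belonging to this constraint.*

*Proof of Theorem 6.* Apply Theorem 3. Whenever it returns a grid, remove the arc given by Lemma 10 from that constraint and repeat. The intended assignment survives, and there are at most a bounded times polynomial number of rounds. ∎

### 5.3 Proof of Lemma 10

Let the grid consist of the arcs $e_{ij}$, and let $v$ be the arc of $X$ belonging to the constraint. The rows are ordered by a flow path $P$ in a network of $w$. The columns are ordered by a flow path in a network of $w'$. We make all definitions for rows. The same definitions apply to columns and are marked with a prime.

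**Windows.** Let $f_i$ and $l_i$ be the first and last arcs of row $i$ on $P$, and discard the two outer rows. The *in-window* of row $i$ is $\mathrm{far}(l_i)\setminus\mathrm{far}(l_{i-1})$. Its *out-window* is $\mathrm{near}(f_{i+1})\setminus\mathrm{near}(f_i)$. Windows of the same kind are pairwise disjoint.

For a flow path $Q$, let $\varphi_i(Q)$ be the head of its arc leaving $\mathrm{far}(l_{i-1})$. Let $\mu_i(Q)$ be the tail of its arc leaving $\mathrm{near}(f_{i+1})$. The *type* of an arc $e$ in row $i$ records three things:

- the paths $Q$ such that $\varphi_i(Q)$ reaches the tail of $e$ inside the in-window;
- the paths $Q$ such that the head of $e$ reaches $\mu_i(Q)$ inside the out-window;
- which of these vertices lie on the dial.

Reachability here is in the network without the augmenting arcs and without deleting $X$.

Suppose that $v$ is in row $i$, and let $Y$ be a side with cut $Z$. Then $\mathrm{near}(f_i)\subseteq Y\subseteq\mathrm{far}(l_i)$. The path of Lemma 9 through $v$ lies in $Y$ before $v$ and outside $Y$ after it. So it arrives at $v$ from some $\varphi_i(Q)$ inside the in-window, and continues to some $\mu_i(Q^*)$ inside the out-window.

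By the bipartite Ramsey theorem, pass to a large subgrid whose arcs all have the same row type and the same column type. We keep the original windows. If one of the recorded sets is empty, none of these arcs is $v$, and we are done.

**Choosing the arc.** Consider a set $I$ of $m$ rows and a path $Q$ recorded in the type.

- If the vertices $\varphi_i(Q)$, $i\in I$, lie in $G$, mark their positions selected by Lemma 2 for reachability from the start of the network, with budget $k+1$. Also mark the positions selected by the dual of Lemma 8 on the reversed sequence.
- If the vertices $\mu_i(Q)$ lie in $G$, mark their positions selected by the dual of Lemma 2 for reaching the end, with the same budget, and those selected by Lemma 8.

The number of marked positions is bounded independently of $m$. Fix a bounded $m$ that exceeds it by three. By Ramsey's theorem for $m$-sets, we can pass to many rows on which the marked positions are the same for every $I$. Some position $\rho$ with $1<\rho<m$ is then never marked.

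Do the same for columns. Output the arc in the middle row $i^*$ and the middle column $j^*$. Below, "many" means more than a bounded number, which we secure by the choice of $r$.

Assume for a contradiction that this arc is $v$. Fix the paths $Q,Q^*$ supplied by $v$, and write $\varphi_i,\mu_i$ for the corresponding vertices. Rows before $i^*$ are *early* and rows after it are *late*.

A row is *clean* if none of its grid arcs is in $X$ and neither of its windows contains an arc of $X$. All but $3k$ rows are clean. We use only clean rows and columns. The paths recorded in their types survive in $G-X$, apart from their portions on the dial.

**Claim.** *If the $\varphi_i$ lie in $G$, then many early rows have $\varphi_i\in R$. If the $\mu_i$ lie in $G$, then many late rows have $\mu_i\notin R$.*

To prove this, delete $\delta_G(R)$ and the dial arc of $\lambda(w)$ from the network. The start still reaches $\varphi_{i^*}$. It reaches no late $\varphi_i$, since these lie outside $Y$. It reaches no vertex of $G$ outside $R$.

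If $m$ early vertices $\varphi_i$ were outside $R$, we could choose $I$ with $i^*$ in position $\rho$ and with $\varphi_{i^*}$ its only reachable vertex. Lemma 2 would then have marked $\rho$. The second statement is dual. This proves the claim.

Suppose instead that the $\varphi_i$ lie on the dial. Then the network is an in-network, and we say that the rows *have private sources*. Each $e_{ij}$ is reached inside its in-window from a source $s_{ij}$, attached to a dial vertex $\gamma_h$ of that window. Let $c_{ij}=x_h$.

Dial indices decrease from one window to the next, and the path through $v$ attaches at or above $\lambda(w)$. So for early rows $i$,
$$s_{ij}\not\le c_{ij},\qquad \lambda(w)\le c_{ij},\qquad s_{ij}\le c_{i'j'}\ \text{ whenever }i'<i.\tag{2}$$

Dually, if the $\mu_i$ lie on the dial, the rows *have private sinks*. One network cannot give both. Up to duality and exchanging rows with columns, three cases remain.

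**Case 1: the rows have private sources, and the columns do not have private sinks.** Choose a late row $i_0$ with $g(\mu_{i_0})\le\lambda(w)$. Choose a late column $j_0$ with $t_0:=g(\mu'_{j_0})\notin\mathcal U'$.

Choose an early column $j_1$ whose entry has a label $s_0\in\mathcal U'$. Here $s_0$ is $g(\varphi'_{j_1})$, or the private source of $e_{i_0j_1}$ if the columns have private sources. Then $s_0\not\le t_0$.

The path through $e_{i_0j_1}$ shows that $s_0\le g(\mu_{i_0})\le\lambda(w)$. The paths through $e_{ij_0}$ show that $s_{ij_0}\le t_0$. By (2), the pairs $(s_{ij_0},c_{ij_0})$ for early $i$, with zeroth pair $(s_0,t_0)$, form a ladder of order $N$. This is a contradiction.

**Case 2: the rows have private sources, and the columns have private sinks.** By the claim, some early $\varphi'_j$ has label at least $\lambda(w')$, and it reaches some late $\mu_i$ of label at most $\lambda(w)$. Hence $\lambda(w')\le\lambda(w)$.

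For late columns $j$, the dual of (2) gives sinks $t_{ij}$ and elements $d_{ij}\in C_{w'}$ with
$$d_{ij}\not\le t_{ij},\qquad d_{ij}\le\lambda(w'),\qquad d_{ij}\le t_{i'j'}\ \text{ whenever }j'<j.$$
The path through $e_{ij}$ gives $s_{ij}\le t_{ij}$.

Take $N^2$ early rows other than the first, and $N^2$ late columns other than the last. Assign to each $p\in[N]^2$ the arc whose row is the row-major rank of $p$ and whose column is its column-major rank.

Neither $C_w$ nor $C_{w'}$ is a singleton. So there is a fork above $\max C_w$ and a fork below $\min C_{w'}$. These elements form a web of order $N$, a contradiction.

**Case 3: all of $\varphi_i,\mu_i,\varphi'_j,\mu'_j$ lie in $G$.** Keep only the early and late rows and columns provided by the claim. Let $a$ be the join of all $g(\varphi_i)$, and $b$ the join of all $g(\varphi'_j)$. The paths through the arcs $e_{ij}$ give
$$g(\mu_i)\ge g(\varphi_i)\vee b,\qquad g(\mu'_j)\ge g(\varphi'_j)\vee a.$$
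In particular $b\in\mathcal U'$ and $a\notin\mathcal U'$, so $b\not\le a$. Symmetrically, $a\not\le b$.

A frame with lower elements below $a$ and upper elements above $b$, together with a frame with $a$ and $b$ exchanged, would form a knot. By symmetry, assume that no frame of the first kind exists.

Then the elements $x\vee b$ with $x\le a$ form a chain. Indeed, if $x\vee b$ and $y\vee b$ were incomparable, then $(x,x,y;\,y\vee b,x\vee b,y\vee b)$ would be such a frame. By Lemma 1(b), this chain has at most $N$ elements.

We can therefore choose $I$, with $i^*$ in position $\rho$, so that $g(\varphi_i)\vee b$ equals some $P^-$ on its early rows and some $P^+$ on its late rows. Put $p^\pm=a\wedge P^\pm$. Then $p^-,P^-\in\mathcal U$ and $p^+,P^+\notin\mathcal U$.

Suppose there were both a fork with $b^-\ge P^-$ and $b^+\ge P^+$, and a fork with $a^-\le p^-$ and $a^+\le p^+$. With $s=p^-$ and $t=P^+$ they would form a frame of the excluded kind. So one of the following holds.

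*(i) Every element above $P^-$ is comparable with every element above $P^+$.* Then $P^+<P^-$, and $P^-$ is high. Apply Lemma 8 to $(\mu_i)_{i\in I}$ with $c=P^-$. Items 1 and 2 follow from the lower bounds on $g(\mu_i)$.

The set $E$ is contained in $R$, while the path of Lemma 9 continues from $\mu_{i^*}$ outside $R$. This path arrives at a vertex of $W$ or, in an out-network, at a sink $t\not\ge\lambda(w)$. In an out-network we also have $\lambda(w)\le P^-$. So item 3 holds, and $\rho$ was marked.

*(ii) Every element below $p^-$ is comparable with every element below $p^+$.* Then $p^+<p^-$, and $p^+$ is low. We have $g(\varphi_i)\le p^-$ on the early rows and $g(\varphi_i)\le p^+$ on the late rows. The dual argument, with $c=p^+$, shows that $\rho$ was marked.

Both alternatives contradict the choice of $\rho$. ∎

## 6 Hardness

We reduce from Clique, with a graph on $[\nu]$ and clique size $r$. Put $n=\nu^2$.

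### 6.1 Choosing the Demand Graph

If some member of $\mathcal H$ has a knot, fix that member. Otherwise $\mathcal H$ has ladders of all orders or webs of all orders, and its lattices have polynomial size by Lemma 1(a).

In an obstruction, each pair $x\not\le y$ can be replaced by a source below $x$ and a sink above $y$ that form a demand. Each fork is likewise certified by two demands. Delete all other terminals.

By the product Ramsey theorem, we may pass to a smaller obstruction in which adjacency and equality of terminals depend only on their roles and on the coordinatewise order of their indices. There are finitely many such rules, so one rule occurs for all orders. Using it, we construct in polynomial time a member of $\mathcal H$ with a ladder of order $2n+2$ or a web of order $\nu$.

### 6.2 Selectors and Tracks

We describe an instance in which certain vertices can be deleted at given costs. Splitting each of these into parallel arcs, and making all other arcs undeletable, gives an arc instance.

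To impose $z\ge\alpha$ on the label of $z$, add arcs to $z$ from all sources below $\alpha$. The condition $z\le\alpha$ is imposed dually.

A *selector* is a path $z_0y_1z_1\dots y_nz_n$ with arcs in both directions. Only the $y_i$ are deletable, each at cost $r^2+1$. In every selector below, no single label meets the conditions at both ends, so the selector must be cut. The budget will allow exactly one cut in each.

If $y_\pi$ is deleted, the selector has *position* $\pi$. The vertices before $y_\pi$ are *early* and those after it are *late*. Every labeling is constant on each of the two parts. Type $(\alpha|\beta)$ means that $z_0=\alpha$ and $z_n=\beta$. A *tie* from one selector to another consists of the arcs $z_qz'_q$ for all $q$.

Take forks $a^\pm$ and $b^\pm$ with $a^-\le b^-$ and $a^+\le b^+$. A *clock* consists of selectors $A,J,B$ of types $(a^-|a^+)$, $(a^-|b^+)$ and $(b^-|b^+)$, with ties $A\to J\to B$. Since $a^+\not\le a^-$ and $b^+\not\le b^-$, the ties force
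$$\mathrm{pos}\,B\le\mathrm{pos}\,J\le\mathrm{pos}\,A.$$

An *upper* selector has $z_0=b^-$, $z_n\le b^+$, and a tie to $B$. Its position is at most $\mathrm{pos}\,B$, because $b^-\not\le b^+$. A *lower* selector has $z_0\ge a^-$, $z_n=a^+$, and a tie from $A$. Its position is at least $\mathrm{pos}\,A$, because $a^-\not\le a^+$.

A *track* consists of a clock and further selectors, including two called $O$ and $I$, with $\mathrm{pos}\,O\le\mathrm{pos}\,A\le\mathrm{pos}\,I$. It has one vertex, called a *point*, for each position. Every track will satisfy:

**(T)** *The point at position $\mathrm{pos}\,A$ must be deleted.*

We combine a *row track* and a *column track* that have the same points in different orders. For each obstruction we also give labels for the *intended state*. In this state all selectors of a track have a common position $\pi$, both tracks select the same point, and that point is deleted. Each surviving point receives the join of the labels of its in-neighbors.

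**Knots.** For a frame, let $I$ be a lower selector of type $(s\vee a^-\,|\,a^+)$. Let $O$ be an upper selector of type $(b^-\,|\,t\wedge b^+)$. The point at position $p$ has an arc from $I.z_{p-1}$ and an arc to $O.z_p$. Property (T) holds because $s\not\le t$.

In the intended state, every other point joins two early vertices or two late vertices of the track, and the frame inequalities permit this. Use one frame of the knot for the row track and the other for the column track. The knot inequalities permit all paths that pass from one track to the other through a point.

**Ladders.** Let $M=2n+2$. For $1\le i\le M$, put $\xi_i=s_i\vee\dots\vee s_M$ and $\eta_i=\xi_i\vee s_0$. Then $\xi_i\not\le\eta_{i+1}$, since $\eta_{i+1}\le t_i$. The elements
$$s=a^-=s_0,\qquad a^+=s_M,\qquad t=b^+=t_0,\qquad b^-=t_1$$
form a frame. Use its track, as constructed for knots, as the row track.

For the column track, define a *soft tie* with offset $h$ from a selector $Y$ to a selector $Y'$. It consists of the arc from $Y.z_n$ to $Y'.z_0$ and the conditions
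$$Y.z_q\ge\xi_{h+q}\quad(1\le q\le n),\qquad Y'.z_q\le\eta_{h+q+1}\quad(0\le q<n).$$
It forces $\mathrm{pos}\,Y'\le\mathrm{pos}\,Y$, as one sees by taking $q=\mathrm{pos}\,Y$.

Take a clock for the same forks, an upper selector $U$, and a lower selector $V$. Add a selector $O$ with $z_0\ge\xi_{n+2}$ and $z_n\le\eta_{n+3}$, and a selector $I$ with $z_0=\xi_{n+2}$ and $z_n\le\xi_{n+3}$. Add soft ties $U\to O$ with offset $1$ and $I\to V$ with offset $n+2$. Attach the points to $I$ and $O$ as before. Property (T) holds because $\xi_{n+2}\not\le\eta_{n+3}$.

The intended labels are:

| | $U$ | $O$ | $I$ | $V$ |
|---|---|---|---|---|
| early | $t_1$ | $\eta_{1+\pi}$ | $\xi_{n+2}$ | $\eta_{n+2+\pi}$ |
| late | $\xi_{1+\pi}$ | $\eta_{n+3}$ | $\xi_{n+2+\pi}$ | $s_M$ |

They satisfy all conditions within the track. Paths between the two tracks are permitted because $\xi_{n+2}\le t_0,t_1$, and because $s_0,s_M\le\eta_i$ for all $i$.

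**Webs.** Both tracks use the forks of the web, an upper selector $O$, a lower selector $I$, and an arc from $O.z_n$ to $I.z_0$.

- In the row track, identify $p$ with its row-major rank. Impose $I.z_{p-1}\le c_p$. The point $p$ is at least $s_p$ and has an arc to $O.z_p$.
- In the column track, identify $p$ with its column-major rank. Impose $O.z_p\ge d_p$. The point $p$ has an arc from $I.z_{p-1}$ and is at most $t_p$.

For $p=\mathrm{pos}\,A$, the vertex $O.z_p$ reaches $I.z_{p-1}$. So (T) follows from $s_p\not\le c_p$ and $d_p\not\le t_p$.

In the intended state, the late part of $O$ and the early part of $I$ share a label. In the column track this label is $a^-\vee a^+\vee\bigvee_{q\ge\pi}d_q$. In the row track it is $a^-\vee a^+\vee\bigvee_qd_q\vee\bigvee_{q>\pi}s_q$. Each uses the order and position of its own track.

Both labels are below $b^\pm$. The first is below $t_q$ for $q<\pi$, and the second is below $c_q$ for $q\le\pi$. Together with $s_p\le t_p$ and $a^+\le c_p,t_p$, this verifies all conditions.

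### 6.3 The Reduction

For each $(i,j)\in[r]^2$, create a row track and a column track with common points $(\alpha,\beta)\in[\nu]^2$. The row track lists the points in row-major order and the column track in column-major order. A point is deletable, at cost $1$, if $i=j$ and $\alpha=\beta$, or if $i\ne j$ and $\alpha\beta$ is an edge. All other points are undeletable.

For row tracks with the same $i$, join their vertices $A.z_{h\nu}$ by arcs in both directions, for each $h$. Since $a^-\not\le a^+$, these tracks must select the same $\alpha$. Join column tracks with the same $j$ in the same way, so that they select the same $\beta$.

The budget is $r^2+1$ times the number of selectors, plus $r^2$. It depends only on $r$.

A clique $v_1,\dots,v_r$ gives a solution: put the tracks of $(i,j)$ into the intended state at $(v_i,v_j)$.

Conversely, a solution cuts each selector exactly once. By (T), it deletes exactly one point for each $(i,j)$, and both tracks select that point. The point has the form $(\alpha_i,\beta_j)$. Its deletability gives $\alpha_i=\beta_i$, and shows that $\alpha_i\alpha_j$ is an edge for $i\ne j$. So the $\alpha_i$ form a clique. This completes the proof of Theorem 1. ∎

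## 7 Conclusion and Discussion

Knots, ladders and webs account for all hardness of Directed Multicut on hereditary classes of demand graphs. The function $f$ in Theorem 1 comes from Ramsey's theorem and is far larger than the bounds known for the special cases. It would be interesting to know whether the $k^{O(k)}$ bound of [CLL+26] for Directed Multiway Cut extends to every tractable class.

Theorem 2 has a deterministic version [KKPW25], so isolation is the only obstacle to a deterministic algorithm. Finally, our classification treats a vertex that is both a source and a sink as two terminals. Requiring such coincidences in every instance gives a finer problem, which we leave open.
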